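\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Drainage basins and Lagrangian torus fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed symplectic manifold admits a Lagrangian torus fibration in the sense of Evans and Mauri: the general fibre is a Lagrangian torus and every singular fibre is stratified by isotropic submanifolds. No assumption is made on the dimension, the topology or the class of the symplectic form, and any given closed Lagrangian submanifold can be placed inside a fibre. The fibres are the connected components of the level sets of a smooth completely integrable system.
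\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq 2$. A fibration of $M$ by Lagrangian tori is the geometric form of a completely integrable system, and it is the basic structure in the approach to mirror symmetry of \cite{SYZ96}. Fibrations without singular fibres are rare, since they force $\chi(M)=0$. The natural existence problem is therefore the following. Which $M$ can be fibred by Lagrangian tori, if singular fibres are allowed but are required to be isotropic?

We show that all of them can. The proof constructs a flow which drains $M$ into a symplectic normal crossing divisor. Two points lie in the same fibre when their trajectories approach the same stratum of the divisor on the same schedule.

\subsection{Lagrangian torus fibrations}

We use the definitions of \cite[Section 2]{EM21}. A \emph{stratification} of a space $B$ is a filtration by closed subsets $\varnothing=B_{-1}\subset B_0\subset\dots\subset B_n=B$ such that each $B_d\setminus B_{d-1}$ is a smooth $d$-manifold, possibly empty.

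\begin{definition}\label{def:fibration}
A \emph{Lagrangian torus fibration} is a continuous map $\pi:M\to B$ with connected fibres onto a stratified space of dimension $n$, such that
\begin{enumerate}
\item over $B\setminus B_{n-1}$ the map $\pi$ is a smooth submersion whose fibres are Lagrangian tori;
\item every other fibre has a stratification by isotropic submanifolds of $M$.
\end{enumerate}
\end{definition}

\begin{example}
The moment map of a toric manifold is a Lagrangian torus fibration. So is the projection of a surface to the Reeb graph of a Morse function.
\end{example}

The content of the definition lies in (2). It is classical that one can pack any $M$ by Darboux balls, cut off the standard action variables in each ball, and obtain smooth commuting functions which are independent almost everywhere, see \cite{Fo88}. The whole complement of the balls then lies in one level set, which has dimension at least $2n-1$.

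\subsection{Main results}

Throughout, $\Lambda\subset M$ is a closed embedded Lagrangian submanifold. It may be empty or disconnected.

\begin{theorem}\label{thm:main}
For every $(M,\omega)$ and every $\Lambda$ there is a Lagrangian torus fibration $\pi:M\to B$ onto a finite cubical complex such that $\Lambda$ is contained in a fibre of $\pi$.
\end{theorem}

Definition \ref{def:fibration} asks only for continuity along the singular fibres. Our fibration is smooth there too, in the following sense.

\begin{theorem}\label{thm:integrable}
The fibration of Theorem \ref{thm:main} can be chosen so that its fibres are exactly the connected components of the level sets of a $C^\infty$ map $(H_1,\dots,H_n):M\to\R^n$. The functions $H_i$ Poisson commute and are independent on an open dense set.
\end{theorem}

In particular, every closed symplectic manifold carries a smooth integrable system all of whose level sets have dimension at most $n$.

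\begin{remark}
The base $B$ is in general not a manifold, the discriminant has codimension one, and the singularities of $(H_1,\dots,H_n)$ may be degenerate. Thus we do not obtain fibrations of the special kind predicted for Calabi--Yau manifolds, nor real analytic integrable systems.
\end{remark}

\subsection{Polarizations and the lifting problem}

The known constructions of torus fibrations use special features of $M$. Almost toric $4$-manifolds were classified by Leung and Symington \cite{LS10}. Ruan \cite{Ru01} and Casta\~no-Bernard and Matessi \cite{CM09} constructed fibrations on certain symplectic Calabi--Yau $6$-manifolds. Harada and Kaveh \cite{HK15} constructed continuous integrable systems, smooth on a dense open set, on projective varieties with a suitable toric degeneration. To our knowledge the general existence problem has remained open.

The closest work is that of Evans and Mauri \cite{EM21}. They extend a fibration from the link of a normal crossing divisor to its complement by the Liouville flow, and add the skeleton as a fibre. We use this idea. They also explain in \cite[Section 2.4]{EM21} why it does not give a straightforward induction on the dimension: the circle bundle over a Lagrangian in the divisor is Lagrangian only if the curvature of the normal bundle vanishes on it.

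Several other ingredients have known precedents. When $[\omega]$ is rational, Donaldson \cite{Do96} constructed symplectic divisors dual to $k[\omega]$. Giroux \cite{Gi17} showed that their complements can be made Weinstein, which extends Biran's decomposition \cite{Bi01} beyond the K\"ahler case. Opshtein \cite{Op13} treated irrational classes by writing $[\omega]$ as a positive combination of divisors. Commuting circle actions near a normal crossing divisor were constructed by McLean \cite{Mc12} and by Tehrani, McLean and Zinger \cite{TMZ18}. Sections concentrated along a Lagrangian appear in \cite{AGM01}.

The new step is the following. We take $n+1$ divisors in each of the classes used to express $[\omega]$. At every point one of them is then absent, so the residues of a Liouville form can be traded among divisors of the same class. We let the residues depend on the moment maps of the circle actions, in such a way that each residue dies out at its own divisor. The result is a smooth vector field on all of $M$. It is not Liouville, but it expands $\omega$ along the fibres which it defines, and this takes the place of the lifting.

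\subsection{Structure of the article}

In Section \ref{sec:pol} we construct the divisors, using a transversality theorem of Auroux. In Section \ref{sec:straight} we make them invariant under circle actions and show that their strata have gradient-like Liouville fields. The vector field is built in Section \ref{sec:field}. In Section \ref{sec:fibration} we extract the fibration and prove the main theorems.

\section{Redundant polarizations}\label{sec:pol}

\subsection{Definitions}

The Hamiltonian vector field of $H$ is given by $\iota_{X_H}\omega=-dH$. The \emph{dual} of a $1$-form $\mu$ is the vector field $V$ with $\iota_V\omega=\mu$, so that
\begin{equation}\label{eq:dual}
V(H)=\mu(X_H).
\end{equation}
The circle is $\R/\Z$. A vector field is \emph{gradient-like} if it has finitely many zeros, all hyperbolic, and has a \emph{Lyapunov function}, that is, a smooth function whose derivative along the field is positive away from the zeros.

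Let $s$ be a section of a Hermitian line bundle with a unitary connection of curvature $-2\pi i\Omega$. Where $s\ne0$ we define a function $\varphi$ and a real $1$-form $\lambda$ by
\begin{equation}\label{eq:forms}
\varphi=-\frac1{2\pi}\log|s|,\qquad d\varphi+i\lambda=-\frac1{2\pi}\frac{\nabla s}{s}.
\end{equation}
Then $d\lambda=\Omega$.

\begin{definition}
A \emph{redundant polarization} of $(M,\omega)$ consists of finitely many such line bundles $L_\alpha$, numbers $a_\alpha>0$ with
$$\sum a_\alpha=1,\qquad \sum a_\alpha\Omega_\alpha=\omega,$$
and $n+1$ sections of each $L_\alpha$. We list all the sections as $s_1,\dots,s_N$ and put $s_I=(s_i)_{i\in I}$. We require that every $s_I$ be transverse to zero, that its zero set $D_I$ be symplectic, and that $\nabla s_j$ preserve orientation on the symplectic normal planes of $D_j=\{s_j=0\}$.
\end{definition}

We also write $\alpha$ for the set of the $n+1$ indices of sections of $L_\alpha$, and $\Omega_j=\Omega_\alpha$ for $j\in\alpha$. Put
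$$D=\bigcup_jD_j,\qquad D_\varnothing=M,\qquad D_I^\circ=D_I\setminus\bigcup_{j\notin I}D_j.$$
Note that $D_I$ is empty for $|I|>n$.

Call $b\in\R^N$ \emph{balanced} if $\sum_{j\in\alpha}b_j=a_\alpha$ for every $\alpha$. In that case $\sum b_j\Omega_j=\omega$. For $|I|\le n$ we have the balanced vector $b^I$ with $b^I_i=0$ for $i\in I$ and $b^I_j=a_\alpha/|\alpha\setminus I|$ for $j\in\alpha\setminus I$. On $D_I^\circ$ consider the restrictions
$$\varphi^I=\sum_{j\notin I}b_j^I\varphi_j,\qquad \lambda^I=\sum_{j\notin I}b^I_j\lambda_j,\qquad m^I=\min_{j\notin I}|s_j|.$$
The form $\lambda^I$ is a primitive of $\omega|_{D_I^\circ}$. Let $Z^I$ be its dual in $D_I^\circ$.

\begin{definition}\label{def:straight}
A redundant polarization is \emph{straight} if near each $D_j$ there is a Hamiltonian circle action $T_j$ which fixes $D_j$ and turns its symplectic normal planes once in the positive direction, and if the moment maps $r_j$, normalized to vanish on $D_j$, satisfy $\{r_i,r_j\}=0$ near $D_i\cap D_j$.

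It is \emph{Weinstein relative to $\Lambda$} if $\Lambda\cap D=\varnothing$ and the following conditions hold.
\begin{enumerate}
\item $Z^I$ is gradient-like for every $I\neq\varnothing$.
\item There is a function $f$ with compact support in $M\setminus D$ such that the dual $Z$ of $\lambda^\varnothing+df$ is gradient-like.
\item $Z$ is tangent to $\Lambda$ and restricts to a Morse--Smale gradient field on $\Lambda$. Near $\Lambda$ we have $Z(\varrho^2)\ge\varrho^2$, where $\varrho$ is the distance from $\Lambda$ in some metric.
\end{enumerate}
\end{definition}

The aim of this section and the next is the following result.

\begin{theorem}\label{thm:pol}
For some $k>0$ the manifold $(M,k\omega)$ has a straight redundant polarization which is Weinstein relative to $\Lambda$.
\end{theorem}

\subsection{The line bundles}\label{sec:bundles}

Identify a closed neighbourhood $U$ of $\Lambda$ with a disc bundle in $(T^*\Lambda,d(p\,dq))$. Fix a compatible almost complex structure $J$ whose metric $g$ is a Sasaki metric on $U$. The gradient of $|p|^2/2$ is then $p\,\p_p$.

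Choose maps from $M$ to a complex projective space, constant near $U$, such that the pull-backs $\tau_1,\dots,\tau_\ell$ of the integral Fubini--Study form give a basis of $H^2(M,U;\R)$. Each $-2\pi i\tau_i$ is the curvature of a line bundle whose connection is trivial over $U$. If we subtract from $\omega$ the differential of an extension of $p\,dq$, we get a closed form vanishing near $U$. Hence
$$\omega=\sum_i t_i\tau_i+d\beta,\qquad t\in\R^\ell,\quad \beta|_U=p\,dq.$$
By Dirichlet's approximation theorem there are integers $k\to\infty$ and vectors $y_k\in\Z^\ell$ with $kt-y_k\to0$. From now on $k$ runs through this sequence.

Let $v_1,\dots,v_\ell$ be the standard basis of $\Z^\ell$ and let $v_0=-v_1-\dots-v_\ell$. Let $a_\alpha$ be the barycentric coordinates of $kt$ in the simplex with vertices $y_k+v_\alpha$. Then $a_\alpha\to1/(\ell+1)$. Put
$$\Omega_\alpha=\sum_i(y_k+v_\alpha)_i\,\tau_i+k\,d\beta.$$
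We have $\sum a_\alpha\Omega_\alpha=k\omega$, and $\Omega_\alpha-k\omega$ is bounded with all its derivatives, independently of $k$. Tensor products give line bundles $L_\alpha$ with curvature $-2\pi i\Omega_\alpha$. Over $U$ they are trivial, with connection $d-2\pi ik\,p\,dq$.

Until the end of Section \ref{sec:straight} we use the form $\omega_k=k\omega$ and measure everything in the metric $kg$. A sequence of sections is \emph{asymptotically holomorphic} if $|\nabla^rs|=O(1)$ and $|\nabla^r\ol\p s|=O(k^{-1/2})$ for every $r\ge0$. Put $\varrho=\sqrt k\,|p|$ on $U$. For the section $e^{-\pi\varrho^2}$, formula \eqref{eq:forms} gives
$$d\varphi+i\lambda=k\big(d|p|^2/2+i\,p\,dq\big),$$
which is complex linear by the choice of $J$. Multiplying by a fixed cut-off function in $U$, we obtain an asymptotically holomorphic section $s^0$ of each $L_\alpha$. If $\Lambda$ is empty, $s^0=0$.

\subsection{Transversality}

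\begin{definition}
The sections $s_1,\dots,s_N$ are \emph{$(C,\delta)$-admissible} if $|s_j|\le C$, $|\nabla s_j|\le C$ and $|\ol\p s_j|\le\delta$ for all $j$, and if for every $I$ the map $\nabla s_I$ has a right inverse of norm at most $C$ wherever $\max_{i\in I}|s_i|\le1/C$.
\end{definition}

Near the boundary of a stratum, admissibility alone controls the Liouville field.

\begin{lemma}\label{lem:poles}
Given $C$ there are $c,\delta>0$, independent of $k\gg 0$, with the following property. Any $(C,\delta)$-admissible sections form a redundant polarization of $(M,\omega_k)$, and $Z^I(\varphi^I)>0$ at all points of $D_I^\circ$ where $m^I\le c$.
\end{lemma}

\begin{proof}
Implicit constants depend only on $C$, $n$ and $N$. If $\xi\in TD_I$, then $|\nabla_{J\xi}s_I|=O(\delta|\xi|)$. So $J\xi$ is within $O(\delta|\xi|)$ of $TD_I$. For small $\delta$ it follows that $D_I$ is symplectic and that the orientation condition holds.

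Fix a point of $D_I^\circ$ and write $m=m^I$ and $Z=Z^I$. The formulas for $d\varphi^I$ and $\lambda^I$ define covectors on $TM$ of norm $O(1/m)$, and $d\varphi^I-\lambda^I\circ J=O(\delta/m)$. Choose $Z'\in TD_I$ within $O(\delta|Z|)$ of $JZ$. Then
\begin{equation}\label{eq:lyap}
d\varphi^I(Z)=\lambda^I(Z')+O(\delta|Z|/m)=\omega_k(Z,Z')+O(\delta|Z|/m)\ge\tfrac12|Z|^2-O(\delta|Z|/m).
\end{equation}

Suppose that $m=|s_{j_0}|\le c\le 1/C$ with $j_0\notin I$, and let $K=\{j:|s_j|\le1/C\}$. The right inverse of $\nabla s_K$ gives a vector $\xi$ with $|\xi|\le C$ such that $\nabla_\xi s_{j_0}=is_{j_0}/m$ and $\nabla_\xi s_j=0$ for all other $j\in K$. Then $\xi\in TD_I$, and
$$|\omega_k(Z,\xi)|=|\lambda^I(\xi)|\ge \frac{b^I_{j_0}}{2\pi m}-O(1).$$
The weights $b^I_{j_0}$ are bounded below. So for small $c$ we have $|Z|\ge c'/m$ with $c'>0$ independent of $\delta$. For small $\delta$ the right hand side of \eqref{eq:lyap} is then positive.
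\end{proof}

On the rest of the stratum we need transversality of $1$-jets. Let $E$ be the direct sum of our $N$ line bundles. Put $\mathcal J^1E=E\oplus(T^{*1,0}M\otimes E)$ and $j^1s=(s,\p s)$. We write jets as $(\sigma_j,\sigma_j')_{j\le N}$. For $K\neq\varnothing$ let $Y_K=\{\sigma_j=0,\ j\in K\}$, and let $Y_K'\subset Y_K$ be the locus where the covectors $\sigma'_j$, $j\in K$, are linearly dependent.

By Section \ref{sec:bundles}, the bundles $E$ are asymptotically very ample and locally splittable in the terminology of \cite{Au01}. We use the following case of Theorem 1.1 and Proposition 3.1 of that paper.

\begin{theorem}[Auroux]\label{thm:auroux}
Let $S_1,\dots,S_r\subset\mathcal J^1E$ be subbundles whose fibres, in any frames of $TM$ and of the summands of $E$, are fixed complex submanifolds of the model fibre. Assume that $\ol S_i\setminus S_i\subset\bigcup_KY'_K$ for each $i$. Then for every $\delta_0>0$, any asymptotically holomorphic sections of $E$ can, for large $k$, be changed by less than $\delta_0$ in $C^2$ to asymptotically holomorphic sections whose $1$-jets are transverse to all $Y_K$ and all $S_i$, uniformly in $k$.
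\end{theorem}

Here uniform transversality means that there is $\eta>0$ such that, wherever the jet is within $\eta$ of one of the submanifolds, it is transverse to it with minimum angle at least $\eta$. The hypothesis on $\ol S_i\setminus S_i$ makes the collection $\{Y_K,S_i\}$ a Whitney quasi-stratification in the sense of \cite[Section 3.2]{Au01}, because no jet section can meet $Y_K$ transversely at a point of $Y_K'$.

\begin{proposition}\label{prop:sections}
For every $\delta_0>0$ there are a constant $C$ and, for large $k$, sections $s_j$ which are $(C,Ck^{-1/2})$-admissible and satisfy $|s_j-s^0|_{C^1}\le\delta_0$. Moreover, for every $c>0$ and $|I|<n$ the following hold on $\{m^I\ge c\}\subset D_I$.
\begin{enumerate}
\item The second fundamental form of $D_I$, the function $\varphi^I$ and the field $Z^I$ are bounded with all derivatives, uniformly in $k$.
\item $Z^I-\nabla\varphi^I\to0$ in $C^1$ as $k\to\infty$.
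\item There is $\eta>0$ such that for large $k$, wherever $|Z^I|\le\eta$, all eigenvalues of the Hessian of $\varphi^I$ have absolute value at least $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\hat b^I=\lim_kb^I$. For $|I|<n$ let $S_I$ be the set of jets such that $\sigma_j=0$ exactly for $j\in I$, the $\sigma_i'$ with $i\in I$ are independent, and
\begin{equation}\label{eq:stratum}
\sum_{j\notin I}\hat b_j^I\,\sigma_j'/\sigma_j\in\operatorname{span}_\C\{\sigma_i':i\in I\}.
\end{equation}
This condition does not depend on frames. It defines a complex submanifold of the fibre, since it can be solved for one of the $\sigma'_j$ modulo the span.

Consider a point of $\ol S_I$ and let $K\supset I$ be the set of $j$ with $\sigma_j=0$ there. Suppose that the $\sigma_j'$, $j\in K$, are independent. In \eqref{eq:stratum} the terms with $j\notin K$ stay bounded as we approach the point. By independence, the coefficients $\hat b^I_j/\sigma_j$ with $j\in K\setminus I$ stay bounded too. Thus $K=I$ and the point belongs to $S_I$. We can therefore apply Theorem \ref{thm:auroux} to the $S_I$ and the section $(s^0,\dots,s^0)$. Uniform transversality to the $Y_K$ gives admissibility.

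It suffices to check (1)--(3) along a subsequence of an arbitrary sequence of points $x_k\in\{m^I\ge c\}$. Use normal coordinates and the radial gauge at $x_k$. After passing to a subsequence, all the data converge in $C^\infty$ on the unit ball. In the limit the structure is the flat K\"ahler structure of $\C^n$, the sections are holomorphic, $D_I$ is a transversely cut out complex submanifold, and the weights are $\hat b^I$. The limit of $d\varphi^I+i\lambda^I$ is complex linear, so $Z^I=\nabla\varphi^I$ in the limit. This gives (1) and (2).

Suppose in addition that $Z^I(x_k)\to0$. Then the limit jet at the origin lies in $S_I$, and it is transverse to $S_I$ because the transversality is uniform. On the limit jet the equations of $S_I$ read $s_I=0$ and $\p\varphi^I|_{TD_I}=0$. So the origin is a nondegenerate critical point of the limit of $\varphi^I$. This gives (3).
\end{proof}

\section{Straightening of the crossings}\label{sec:straight}

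\subsection{Construction of the circle actions}

We need a version of the regularization of \cite{Mc12,TMZ18} which keeps the sections almost holomorphic.

\begin{lemma}\label{lem:straight}
Given $C$ there are $C',\delta'>0$, independent of $k$, with the following property. Let $0<\delta\le\delta'$ and $c>0$. Any $(C,\delta)$-admissible sections can be changed to $(C',C'\delta)$-admissible sections which form a straight polarization. For every $I$ the change preserves the set $\{m^I>c\}\subset D_I$ and the restrictions of all the sections to it.
\end{lemma}

\begin{proof}
We fix $k$ and treat $D_1,\dots,D_N$ in turn. Before step $i$ we assume that the actions $T_l$ have been constructed for $l<i$, that their moment maps commute as in Definition \ref{def:straight}, and that for $l<i\le j$ the divisor $D_j$ is $T_l$-invariant near $D_l$. Each step will change the admissibility constants by an amount depending only on the previous ones.

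\emph{The action $T_i$.} There is an auxiliary metric which is $T_l$-invariant near $D_l$ for every $l<i$. To get it, average successively over each $T_l$ and interpolate with the previous metric by a cut-off function of $r_l$. Since the moment maps commute, each operation keeps the invariance gained earlier.

The exponential map of this metric identifies a neighbourhood of $D_i$ with a neighbourhood of the zero section in $\nu=(TD_i)^\omega$. The rotation of the oriented Euclidean planes of $\nu$ preserves $\omega_k$ at the points of $D_i$. Hence the average of $\omega_k$ under rotation agrees with $\omega_k$ at those points. Apply Moser's argument to these two forms, with the primitive given by the radial homotopy formula. It corrects the identification by a diffeomorphism tangent to the identity along $D_i$, after which the rotation is symplectic. This is $T_i$. It is Hamiltonian because the neighbourhood retracts to the fixed set.

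All these operations are natural. So near $D_l\cap D_i$ the corrected identification is $T_l$-equivariant, and $r_i$ is $T_l$-invariant.

\emph{The new sections.} Write points of the tube as $(x,z)$ with $x\in D_i$ and $z\in\nu_x$. For any $\epsilon>0$ there is a smooth function $\chi:[0,\infty)\to[0,1]$ which vanishes near $0$, equals $1$ on $[\epsilon,\infty)$ and satisfies $|t\chi'(t)|\le\epsilon$. Define $\kappa:M\to M$ by
$$\kappa(x,z)=(x,\chi(|z|)z)$$
in the tube and by the identity elsewhere. For $j>i$ replace $s_j(y)$ by the parallel transport of $s_j(\kappa(y))$ along the radial segment from $\kappa(y)$ to $y$. Leave $s_1,\dots,s_i$ unchanged.

The new divisors are $\kappa^{-1}(D_j)$. They are $T_i$-invariant near $D_i$, where $\kappa$ is the projection. For small $\epsilon$ they are still $T_l$-invariant near $D_l$, because $\kappa$ commutes with $T_l$ there.

\emph{Estimates.} Up to errors which tend to zero with $\epsilon$, the new section at $(x,z)$ has the value $s_j(x)$ and the derivative $\nabla s_j(x)\circ P$. Here $P$ is the identity on $T_xD_i$ and multiplication by $\chi(|z|)$ on $\nu_x$. The spaces $T_xD_i$ and $\nu_x$ are within $O(\delta)$ of a pair of orthogonal complex subspaces. So $P$ is bounded and commutes with $J$ up to $O(\delta)$. This gives the bounds on $\nabla s_j$ and $\ol\p s_j$.

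Suppose that the new sections with indices in $I$ have norm at most $1/(2C)$ at $(x,z)$, and put $I'=I\setminus\{i\}$. The old map $\nabla s_{I'\cup\{i\}}$ has a bounded right inverse at $x$, hence so does $\nabla s_{I'}|_{T_xD_i}$. This restriction is not affected by $P$. Also $\nabla s_i$ is unchanged, vanishes on $T_xD_i$ and has a bounded right inverse. Thus the new map $\nabla s_{I'\cup\{i\}}$ is, up to a small error, block triangular with bounded entries and uniformly surjective diagonal blocks. It has a right inverse bounded in terms of $C$, and so does $\nabla s_I$.

Finally, consider the last assertion of the lemma. If $i\in I$, then step $i$ changes nothing on $D_i\supset D_I$. If $i\notin I$, choose $\epsilon$ so small that step $i$ is supported in $\{|s_i|<c\}$.
\end{proof}

\subsection{Lyapunov functions}

As in \cite{Gi17}, uniform transversality of the derivative is what makes the Liouville fields gradient-like.

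\begin{proof}[Proof of Theorem \ref{thm:pol}]
We choose constants in the following order. Fix a small $\delta_0$, to be used near $\Lambda$. Proposition \ref{prop:sections} gives $C$, and Lemma \ref{lem:straight} gives $C'$. Lemma \ref{lem:poles} applied to $C'$ gives $c$, which we decrease so that $|s_j|>c$ on $\{\varrho\le3\}$. Now take $k$ large and straighten the sections without changing the sets $\{m^I>c/4\}$. Then $Z^I(\varphi^I)>0$ on $\{m^I\le c\}$, and Proposition \ref{prop:sections} still applies on $\{m^I>c/4\}$. For $|I|=n$ the set $D_I$ is finite and there is nothing to prove.

Let $|I|<n$. The zeros of $Z^I$ lie in $\{m^I>c\}$. In normal coordinates $y$ of $D_I$ at a zero $x$ we have
$$Z^I=(Q+o(1))y+O(|y|^2),\qquad \nabla\varphi^I=e+Qy+O(|y|^2).$$
Here $Q$ is symmetric with uniformly bounded inverse, $e=o(1)$, and $o(1)$ refers to $k\to\infty$. So the zeros are hyperbolic and uniformly separated, and there are finitely many of them.

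Fix a small radius $R$, independent of $k$. On the $2R$-ball about each zero, subtract from $\varphi^I$ the function $\langle e,y\rangle$ times a cut-off function equal to $1$ on the $R$-ball. These balls are disjoint and lie in $\{m^I>c/2\}$. Call the result $\psi^I$. On the $R$-balls,
$$Z^I(\psi^I)=|Qy|^2+o(1)|y|^2+O(|y|^3),$$
which is positive for $y\neq0$. On the rest of $\{m^I\ge c/2\}$ the norm $|Z^I|$ is bounded below independently of $k$. Indeed, by Proposition \ref{prop:sections} and the inverse function theorem, a point where it is small enough is within distance $R$ of a zero. As $Z^I-\nabla\psi^I=o(1)$, we get $Z^I(\psi^I)>0$ there too. On $\{m^I\le c/2\}$ we have $\psi^I=\varphi^I$. Thus $\psi^I$ is a Lyapunov function for $Z^I$.

It remains to adjust $Z^\varnothing$ near $\Lambda$. On $\{\varrho\le3\}$ we can write $s_j=s^0e^{\gamma_j}$ with $|\gamma_j|_{C^1}=O(\delta_0)$. Since $\sum b^\varnothing_j=1$, it follows for large $k$ that
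$$\lambda^\varnothing=k\,p\,dq+df_1,\qquad\psi^\varnothing=\varrho^2/2+f_2,\qquad |f_1|_{C^1}+|f_2|_{C^1}=O(\delta_0),$$
with an absolute implicit constant. Let $\chi$ equal $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Subtract $d(\chi(\varrho)f_1)$ from $\lambda^\varnothing$ and $\chi(\varrho)f_2$ from $\psi^\varnothing$. On $\{1\le\varrho\le3\}$ the new field and the new gradient are both within $O(\delta_0)$ of $p\,\p_p$, so the Lyapunov inequality holds if $\delta_0$ is small. On $\{\varrho\le1\}$ the field and the function are exactly $p\,\p_p$ and $\varrho^2/2$.

Now $k$ is fixed. Choose a function $h$ on $\Lambda$ with a Morse--Smale gradient $W$. For small $t>0$, add $-t\,d\big(\chi(2\varrho)\,k\langle p,W\rangle\big)$ to the form and $t\chi(2\varrho)h$ to the function. On $\{\varrho\le1/2\}$ the field becomes the sum of $p\,\p_p$ and the cotangent lift of $tW$. The derivative of the function along it is $(1+O(t))\varrho^2+t^2W(h)$. The zeros on $\Lambda$ are hyperbolic, with normal eigenvalues close to $1$. On $\{1/2\le\varrho\le1\}$ the Lyapunov inequality persists for small $t$. This gives (2) and (3) of Definition \ref{def:straight}.
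\end{proof}

\section{The drainage field}\label{sec:field}

The main theorems are unaffected by rescaling $\omega$. We therefore assume that $(M,\omega)$ itself has a polarization as in Theorem \ref{thm:pol}. No further uniformity in $k$ is needed.

\subsection{Invariant primitives}

Write $X_j=X_{r_j}$ and $a=\min a_\alpha$. By the Morse--Bott lemma, near each point of $D_j$ we have $r_j=\pi|z_j|^2$ for a submersion $z_j$ to $\C$. Near a point of $D_I$ the map $z_I$ is a submersion to $\C^I$.

The orientation condition gives a constant $\gamma>0$ with $\lambda_j(X_j)\le-\gamma$ near $D_j$. It also shows that the integral of $\lambda_j$ over a $T_j$-orbit tends to $-1$ as the orbit shrinks to $D_j$. For $l\ne j$ the field $X_j$ is tangent to $D_l$, so $\nabla_{X_j}s_l$ vanishes on both $D_l$ and $D_j$. These are transverse, hence $\nabla_{X_j}s_l=O(|s_l||s_j|)$, and $\lambda_l(X_j)\to0$ uniformly as $r_j\to0$.

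Choose $\ve>0$ with $12(n+1)\ve\le a$, so small that the compact tubes $U_j=\{r_j\le5\ve\}$ have the following properties.
\begin{itemize}
\item $\{r_i,r_j\}=0$ on $U_i\cap U_j$.
\item No $n+1$ tubes have a common point, and each component of $\bigcap_{i\in I}U_i$ contains at most one component of $D_I$.
\item For each $I$, the hypersurfaces $\{r_j=\ve\}$, $j\notin I$, and $D_I$ are mutually transverse.
\item On $U_j$, wherever the forms are defined,
\begin{equation}\label{eq:residues}
\lambda_j(X_j)\le-\gamma,\qquad |\lambda_l(X_j)|\le\frac{\gamma a}{4(n+1)}\quad(l\ne j).
\end{equation}
\end{itemize}

Let $G$ be a smooth function with $G(r)=r$ for $r\le4\ve$ which is constant near $5\ve$. The flows $h_j^t$ of the Hamiltonians $G(r_j)$ extend by the identity to commuting symplectomorphisms of $M$. They preserve every $U_l$, $r_l$ and $X_l$. Define operators on forms by
$$A_j=\int_0^1(h_j^t)^*\,dt,\qquad A=A_1\cdots A_N,$$
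and put $\ol\lambda_l=A\lambda_l$. The operator $A$ commutes with $d$ and fixes $\omega$. The forms $\ol\lambda_l$ satisfy \eqref{eq:residues}, and they are $T_j$-invariant on $\{r_j\le4\ve\}$.

\begin{lemma}\label{lem:forms}
\begin{enumerate}
\item For a balanced vector $b$ we have $\sum b_l\,d\ol\lambda_l=\omega$, and
$$\sum_lb_l\ol\lambda_l(X_j)=r_j-b_j\quad\text{on }\{r_j\le4\ve\}\setminus D.$$
\item The form $r_l\ol\lambda_l$ extends smoothly over $D_l$ and vanishes at the points of $D_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first identity follows by applying $A$ to $\sum b_l\Omega_l=\omega$. So $\lambda=\sum b_l\ol\lambda_l$ is a $T_j$-invariant primitive of $\omega$, and $d(\lambda(X_j))=-\iota_{X_j}\omega=dr_j$. By the limits computed above, $\lambda(X_j)\to-b_j$ as $r_j\to0$.

(2) The operators $A_j$ commute with each other and with multiplication by $r_l$, so it is enough to consider $r_lA_l\lambda_l$. Take local coordinates $(x,z)$ in which $T_l$ rotates $z$. Put $z=\tau e^{2\pi i\theta}$, where $\tau$ may have either sign. In a local frame $s_l=\tau S(x,\tau,\theta)$, with $S$ smooth and nonvanishing. Hence $\lambda_l$ is a smooth form in $(x,\tau,\theta)$, invariant under $(\tau,\theta)\mapsto(-\tau,\theta+\frac12)$.

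In its average over $\theta$, the coefficients of $dx$ and $d\theta$ are even in $\tau$, and the coefficient of $d\tau$ is odd. A smooth even function of $\tau$ is a smooth function of $\tau^2$ \cite{Wh43}. So $A_l\lambda_l$ is a combination of $dx$, $\tau\,d\tau$ and $d\theta$ with coefficients smooth in $(x,z)$. For the same reason $r_l/\tau^2$ is smooth. It remains to note that $\tau\,d\tau$ and $\tau^2d\theta$ are smooth and vanish at $z=0$.
\end{proof}

\subsection{Variable residues}

Choose smooth functions $u$ and $w$ on $[0,5\ve]$ such that
\begin{itemize}
\item $u(r)=2r$ and $w(r)=0$ for $r\le\ve$;
\item $u(r)=6\ve$ and $w(r)=1$ for $r\ge3\ve$;
\item $r<u(r)\le6\ve$ and $0\le w(r)\le1$ for all $r>0$.
\end{itemize}
Extend $u_j=u(r_j)$ and $w_j=w(r_j)$ to $M$ by constants. For $j\in\alpha$ define
\begin{equation}\label{eq:weights}
b_j=u_j+\Big(a_\alpha-\sum_{l\in\alpha}u_l\Big)\frac{w_j}{\sum_{l\in\alpha}w_l}.
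\end{equation}
This is where redundancy is used. Every point lies outside at least one of the $n+1$ tubes $U_l$, $l\in\alpha$, so the denominator is at least $1$.

At every point the vector $b$ is balanced, and $b_j\ge u_j\ge0$. We have $b_j=2r_j$ where $r_j\le\ve$, and $b_j\ge a/(2n+2)$ where $w_j=1$. Near any point, $b$ is a function of those $r_l$ which are at most $3\ve$ at that point.

Call a function $f$ on $M$ \emph{invariant} if $df(X_j)=0$ on $U_j$ for all $j$. For small $\ve$ the function in Definition \ref{def:straight} is supported outside the tubes, so it is invariant, and $\Lambda$ misses the tubes.

\begin{definition}
A \emph{drainage field} is the dual $V$ of a form
$$\mu=\sum_jb_j\ol\lambda_j+df,$$
where $b$ is given by \eqref{eq:weights} and $f$ is invariant.
\end{definition}

By Lemma \ref{lem:forms}(2), the form $\mu$ and the field $V$ are smooth on all of $M$.

\begin{lemma}\label{lem:field}
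A drainage field has the following properties.
\begin{enumerate}
\item $V(r_j)=r_j-b_j$ on $\{r_j\le4\ve\}$. In particular $V(r_j)=-r_j$ on $\{r_j\le\ve\}$, and $V$ is tangent to every $D_I$.
\item $V(r_j)<0$ on $U_j\setminus D_j$.
\item The restriction of $L_V\omega$ to $D_I^\circ$ is $\omega+\sum_{j\notin I}db_j\wedge\ol\lambda_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:dual} and Lemma \ref{lem:forms}(1), applied at each point to the value of $b$ at that point. It gives (2) on $\{0<r_j\le4\ve\}$, since $b_j\ge u_j>r_j$. On the rest of $U_j$ we use \eqref{eq:residues} and $\sum b_l=1$ to get
$$V(r_j)=\sum_lb_l\ol\lambda_l(X_j)\le-\frac{\gamma a}{2(n+1)}+\frac{\gamma a}{4(n+1)}<0.$$
For (3), note that $L_V\omega=d\mu$. On $D_I$ the terms $b_i\ol\lambda_i$ and the weights $b_i$ with $i\in I$ vanish. Now differentiate the remaining terms and use Lemma \ref{lem:forms}(1).
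\end{proof}

\subsection{Dynamics on the strata}

Define the compact sets
$$K_I=D_I\setminus\bigcup_{j\notin I}\operatorname{int}U_j.$$

\begin{proposition}\label{prop:MS}
There is a drainage field $V$ tangent to $\Lambda$ with the following property. For every $I$, the restriction of $V$ to a neighbourhood of $K_I$ in $D_I$ is gradient-like, and the stable and unstable manifolds of its zeros meet transversely in $D_I$.
\end{proposition}

\begin{proof}
Start with the function $f$ of Definition \ref{def:straight}. On a neighbourhood of $K_I$ in $D_I$ we have $b=b^I$, and all the maps $h_j^t$ fix this neighbourhood pointwise. So $\mu$ restricts there to $\lambda^I$, or to $\lambda^\varnothing+df$ if $I=\varnothing$. Since $V$ is tangent to $D_I$, it agrees there with the gradient-like field of Definition \ref{def:straight}.

It remains to arrange transversality. By Lemma \ref{lem:field}(2), a trajectory joining two zeros in $K_I$ stays in $K_I$. A trajectory which converges to a point of $\Lambda$ lies in $\Lambda$. Transversality holds along it, because the flow on $\Lambda$ is Morse--Smale and the normal directions are expanded.

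Let $O\subset K_I\setminus\Lambda$ be a union of small spherical shells, one around each zero outside $\Lambda$. All other connecting trajectories cross $O$. Any function $f'$ on $D_I$ supported in $\ol O$ has an invariant extension supported in $\bigcap_{i\in I}\{r_i<\ve\}\setminus\bigcup_{j\notin I}U_j$: extend it and average over the actions $T_i$, $i\in I$. Adding this extension to $f$ changes $V|_{D_I}$ by $-X_{f'}$. It has no effect near $\Lambda$ or near $K_{I'}$ for $I'\ne I$. If $f'$ is small, the zeros and the Lyapunov function persist.

By the usual Sard--Smale argument, a generic small $f'$ gives transversality provided the following condition holds. For every connecting trajectory $x(t)$ through $O$ and every nonzero covector $\zeta(t)$ transported along it by the flow, there is $f'$ with $\int\zeta(X_{f'})\,dt\ne0$.

To check this, write $\zeta=\iota_W\omega$, so that $\zeta(X_{f'})=df'(W)$. If $W$ is not tangent to the trajectory at some point of $O$, take $f'$ supported near that point, vanishing on the trajectory, with $df'(W)$ a bump function of $t$. Otherwise $W=e(t)V$ and $\zeta=e(t)\mu$ along an arc in $O$. On $K_I$ we have $L_V\mu=\mu$, so $e'=-e$. For $f'$ supported near a point of the arc we get
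$$\int e\,(f'\circ x)'\,dt=\int e\,(f'\circ x)\,dt,$$
which is nonzero for a bump function.
\end{proof}

\section{The fibration}\label{sec:fibration}

Fix $V$ as in Proposition \ref{prop:MS} and let $\Phi^t$ be its flow.

\subsection{Basins}

By Lemma \ref{lem:field}, a trajectory which meets $U_j$ stays in it. It reaches $\{r_j\le\ve\}$ in finite time, and from then on $r_j$ decays like $e^{-t}$. The points whose forward trajectories meet $U_j$ form an open set, the \emph{basin} of $D_j$. On the basin define the smooth function
$$\rho_j(x)=e^t\,r_j(\Phi^tx),\qquad t\gg0,$$
and put $\rho_j=\infty$ elsewhere. Then $\rho_j\circ\Phi^t=e^{-t}\rho_j$, and
$$\{\rho_j\le\ve e^t\}=\Phi^{-t}\{r_j\le\ve\}$$
is compact. Hence $\rho_j:M\to[0,\infty]$ is continuous. Let $I(x)=\{j:\rho_j(x)<\infty\}$. This set has at most $n$ elements.

\begin{lemma}\label{lem:converge}
Every forward trajectory $\Phi^tx$ converges to a zero $p(x)\in K_{I(x)}$. The field $V$ has finitely many zeros, and all of them are hyperbolic. The stable manifold $W^s(p)$ of a zero $p\in K_I$ is transverse to $D_I$ at $p$.
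\end{lemma}

\begin{proof}
Fix $I$ and put $r=\sum_{i\in I}r_i$. Near $D_I$ the function $\sqrt r$ is comparable to the distance from $D_I$, and it decays like $e^{-t/2}$. So the zeros in $K_I$ are contracting in the directions normal to $D_I$. This gives hyperbolicity and transversality.

Let $\psi$ be a Lyapunov function near $K_I$ in $D_I$, and let $\mathrm{pr}$ be a smooth retraction of a neighbourhood onto $D_I$. For small $\ve'$ consider the compact set $Y=\{r\le\ve'\}\setminus\bigcup_{j\notin I}\operatorname{int}U_j$. On $Y$ we have $V(\psi\circ\mathrm{pr})=V(\psi)\circ\mathrm{pr}+O(\sqrt r)$. So for large $R$ the continuous function
\begin{equation}\label{eq:Psi}
\psi\circ\mathrm{pr}-R\sqrt r
\end{equation}
increases strictly along nonconstant trajectories in $Y$. If $I(x)=I$, then $\Phi^tx$ stays in $Y$ for large $t$. Its limit set therefore consists of zeros in $K_I$. Being connected, it is a single zero.
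\end{proof}

For $p\in K_I$ let $\sigma(p)$ be the dimension of the stable manifold of $p$ within $D_I$. Then $\dim W^s(p)=\sigma(p)+2|I|$. For $c\in[0,\infty)^I$ put
$$\Sigma(p,c)=W^s(p)\cap\{\rho_i=c_i,\ i\in I\}.$$

\begin{proposition}\label{prop:isotropic}
The set $\Sigma(p,c)$ is an isotropic submanifold of $W^s(p)$, of dimension $\sigma(p)+|\{i:c_i>0\}|$.
\end{proposition}

\begin{proof}
For large $t$ the map $\Phi^t$ takes any compact part of $W^s(p)$ into a small local stable manifold. There $\rho_i=\pi|z_i|^2$, and $z_I$ is a submersion by Lemma \ref{lem:converge}. So $\Sigma(p,c)$ is locally the preimage of a torus in $\C^I$ under a submersion. This gives smoothness and the dimension.

Let $\xi$ be tangent to $\Sigma(p,c)$ at $x$, and put $\xi_t=d\Phi^t(\xi)$. We claim that
\begin{equation}\label{eq:claim}
db_j(\xi_t)=0\qquad\text{for all $j$ and all $t\ge0$.}
\end{equation}
Let $I_t$ be the set of $l$ with $\Phi^tx\in\{r_l<4\ve\}$. It increases with $t$ and equals $I$ for large $t$. Near $\Phi^tx$ the weights $b_j$ are functions of the $r_l$ with $l\in I_t$. On a time interval where $I_t$ is constant, Lemma \ref{lem:field}(1) shows that the numbers $y_l=dr_l(\xi_t)$, $l\in I_t$, solve the homogeneous linear system
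$$\dot y_l=y_l-\sum_{i\in I_t}\frac{\p b_l}{\p r_i}\,y_i.$$
For large $t$ we have $y_l=d\rho_l(\xi_t)=0$. Going backwards through the finitely many intervals, we find that $y_l=0$ whenever $l\in I_t$. This proves \eqref{eq:claim}.

Put $I_0=\{i:c_i=0\}$. The set $\Sigma(p,c)$ and its images under the flow lie in $D_{I_0}^\circ$. Let $\xi'$ be a second tangent vector at $x$. By Lemma \ref{lem:field}(3) and \eqref{eq:claim},
$$\frac d{dt}\,\omega(\xi_t,\xi_t')=(L_V\omega)(\xi_t,\xi'_t)=\omega(\xi_t,\xi'_t).$$
So $\omega(\xi_t,\xi'_t)=e^t\omega(\xi,\xi')$. But $\xi_t$ and $\xi_t'$ tend to zero, since they are tangent to a stable manifold. Hence $\omega(\xi,\xi')=0$.
\end{proof}

\subsection{The base}

For each $I$ and each component $C$ of $D_I$ take a cube $[0,\infty]^I$. For $j\in I$ identify its face $\{c_j=\infty\}$ with the cube of the component of $D_{I\setminus\{j\}}$ which contains $C$. This gives a finite cubical complex $B$, stratified by its open faces. Every point of $B$ can be written uniquely as $(I,C,c)$ with $c\in[0,\infty)^I$. Define
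$$\pi(x)=\big(I(x),\ C(x),\ (\rho_i(x))_{i\in I(x)}\big),$$
where $C(x)$ is the component of $D_{I(x)}$ containing $p(x)$.

Let $U_C$ be the component of $\bigcap_{i\in I}U_i$ containing $C$. It is forward invariant and meets $D_I$ only in $C$.

\begin{lemma}\label{lem:base}
The map $\pi$ is continuous and surjective, and its fibres are connected.
\end{lemma}

\begin{proof}
For some $t$ the point $\Phi^tx$ is in the interior of $U_{C(x)}$. The same then holds for all $x'$ near $x$, so $I(x')\supset I(x)$ and $C(x')\subset C(x)$. Thus the cube of $C(x)$ is a face of the cube of $C(x')$. Continuity of $\pi$ now follows from that of the $\rho_j$.

For large $t$ put
$$P_t=\{x\in U_C:\ r_i=e^{-t}c_i\ \text{ for }i\in I,\quad\rho_j\ge\ve\ \text{ for }j\notin I\}.$$
The compact sets $\Phi^{-t}(P_t)$ decrease with $t$, and their intersection is the fibre over $(I,C,c)$. So it is enough to show that $P_t$ is nonempty and connected for large $t$.

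By transversality, $C$ has a tubular neighbourhood whose projection preserves the hypersurfaces $\{r_j=\ve\}$, $j\notin I$, and their sides. On each fibre of this projection the functions $z_i$ are coordinates. Hence for large $t$ the set $P_t$ is a torus bundle over
$$C'=C\cap\{\rho_j\ge\ve,\ j\notin I\}.$$
The set $C\cap D_I^\circ$ is nonempty and connected, since we have removed submanifolds of codimension two. The backward flow preserves $C'$ and takes every compact subset of $C\cap D_I^\circ$ into $C'$. So $C'$ is nonempty and connected, and the same holds for $P_t$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The fibre $\Sigma$ over $(I,C,c)$ is the disjoint union of the isotropic manifolds $\Sigma(p,c)$, where $p$ runs through the zeros in $C\cap K_I$. We check that they form a stratification.

Suppose that points $x_m\in\Sigma(p,c)$ converge to $x\in\Sigma(q,c)$. After a fixed time, all trajectories starting in $\Sigma$ stay in the compact set $Y$ of Lemma \ref{lem:converge}, where \eqref{eq:Psi} is a strict Lyapunov function and the zeros are hyperbolic. So a subsequence of the trajectories of the $x_m$ converges to a broken trajectory. This consists of the trajectory of $x$, followed by a chain of complete trajectories in $Y$ from $q$ to $p$. A complete trajectory in $Y$ lies in $K_I$, because $r$ grows exponentially in negative time. By Proposition \ref{prop:MS}, the index $\sigma$ increases strictly along each link of the chain.

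There are thus two possibilities. Either $\sigma(q)<\sigma(p)$, or the chain is empty, $q=p$, and the subsequence converges to $x$ in the manifold topology of $W^s(p)$. Hence each $\Sigma(p,c)$ is embedded in $M$, and its frontier lies in pieces of smaller dimension. The unions of the pieces of dimension at most $d$ give the required filtration.

Proposition \ref{prop:isotropic} with $c=0$ gives $\sigma(p)\le n-|I|$ for $p\in K_I$. So $\dim W^s(p)\le n+|I|$, which is less than $2n$ when $|I|<n$. It follows that
$$M_0=\{x:|I(x)|=n\}\setminus D$$
is dense in $M$. It is the preimage of the open $n$-cubes, so it is open and $B$ has dimension $n$.

If $|I|=n$, then $C$ is a point, and near it $\rho_i=\pi|z_i|^2$ in the coordinates $z_I$. The flow takes any fibre over the open cube into this chart. So $\pi$ is a smooth submersion on $M_0$, and its fibres there are $n$-tori. They are Lagrangian by Proposition \ref{prop:isotropic}. Together with Lemma \ref{lem:base}, this verifies Definition \ref{def:fibration}.

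Finally, $\Lambda$ is invariant under the flow and misses the tubes. So it lies in the fibre over the vertex of $B$ with $I=\varnothing$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integrable}]
Put $F_j=e^{-\rho_j}$. This function is smooth on the basin of $D_j$ and vanishes outside it. Suppose that $1\le\rho_j(x)=R<\infty$ and let $t=\log(2R/\ve)$. Near $x$ we have $\rho_j=e^t\,r_j\circ\Phi^t$. Since $V$ is smooth and $M$ is compact, the derivatives of $\Phi^t$ of any fixed order grow at most exponentially in $t$. So each derivative of $\rho_j$ at $x$ is bounded by a polynomial in $R$. Therefore all derivatives of $F_j$ tend to zero at the boundary of the basin, and $F_j$ is smooth on $M$.

Near a point $x\in M_0$ the functions $F_j$ with $j\notin I(x)$ vanish. The other $n$ are independent and have Lagrangian common level sets. So $\{F_i,F_j\}=0$ on $M_0$, and by density on $M$.

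The map $F=(F_1,\dots,F_N)$ takes values in the union of the coordinate $n$-planes of $\R^N$. Define
$$H_i=\sum_{j=1}^Nj^{\,i-1}F_j,\qquad i=1,\dots,n.$$
These functions Poisson commute. Any $n$ columns of the matrix $(j^{\,i-1})$ are independent. So the $H_i$ are independent on $M_0$, and $(H_1,\dots,H_n)$ is the composition of $\pi$ with a finite-to-one map $B\to\R^n$. Each level set is thus a finite union of fibres of $\pi$. These fibres are compact, connected and disjoint, so they are its connected components.
\end{proof}

\end{document}
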